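\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theom}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\begin{document}

\title{Root multiplicities for Borcherds algebras and closed paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arunkumar, Kus and Venkatesh expressed root multiplicities of Borcherds algebras through graph colorings, for roots in which each real simple root occurs at most once. We remove this hypothesis. After an elementary reduction, every multiplicity other than the known real and affine ones equals the number of closed Lakshmibai--Seshadri paths of a given weight. The rule involves no signs and no divisor sum. It yields a formula in terms of generalized chromatic polynomials, and in rank two it becomes a count of necklaces.
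\end{abstract}
\maketitle

\section{Introduction}

The denominator identity determines the root multiplicities of a symmetrizable Kac--Moody or Borcherds algebra. The general formulas derived from it, such as those of Berman--Moody \cite{BM} and Kang \cite{Kang}, are alternating sums; see \cite{CFL} for a survey. The aim of this paper is to obtain every multiplicity by counting explicit objects.

Let $\mathfrak g$ be a Borcherds algebra with simple roots $\alpha_i$, $i\in I$, and graph $G$, and put $\eta(\mathbf k)=\sum k_i\alpha_i$. Arunkumar, Kus and Venkatesh \cite{AKV}, extending work of Venkatesh and Viswanath, identified the coefficient of $e^{-\eta(\mathbf k)}$ in the $q$-th power of the denominator with the generalized chromatic polynomial $\pi^G_{\mathbf k}(q)$, up to sign. They deduced
\begin{equation}\label{eq:akv}
\mult\eta(\mathbf k)=\sum_{\ell\mid\mathbf k}\frac{\mu(\ell)}{\ell}\,\bigl|\pi^G_{\mathbf k/\ell}(q)[q]\bigr|,
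\qquad\text{provided $k_i\le1$ for all real $\alpha_i$.}
\end{equation}
This hypothesis makes the Serre relations between adjacent nodes irrelevant. Versions for superalgebras appear in \cite{RA,CKV}. Chakraborty, Saha and Venkatesh \cite{CSV} allow arbitrary $k_i$ when the real and imaginary parts of the diagram are joined by one edge, for roots whose support contains an imaginary node.

For Kac--Moody algebras, multiplicities count standard Lyndon words \cite{LR}, and for indivisible roots in symmetric type they count stable components of nilpotent varieties \cite{BKT,T}. Neither set has a known explicit description in general. Dyck paths were used in rank two in \cite{KLL}, and Tingley \cite{T} and Chan--Tingley \cite{CT} obtained combinatorial upper bounds in ranks two and three.

We impose no condition on $\mathfrak g$ or $\mathbf k$. In Section~\ref{s2} we check that $\mult\eta(\mathbf k)$ is either $0$, $1$, an affine multiplicity, or the multiplicity of an \emph{essential} weight of an indefinite Kac--Moody algebra. Here a weight is essential if no Weyl conjugate of it is supported on a proper subdiagram. Our main result settles this last case.

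\begin{theom}
Let $A$ be an indecomposable symmetrizable generalized Cartan matrix of indefinite type and let $\alpha\in Q_+$ be essential. Then $\mult\alpha$ is the number of closed paths of weight $\alpha$.
\end{theom}

A closed path is a periodic Lakshmibai--Seshadri (LS) path whose directions are isotropic vectors in the closed imaginary cone; see Section~\ref{s3}. Those of weight $\alpha$ are found by writing $\alpha$ as a sum of real roots and testing finitely many inequalities. We know of no earlier rule of this kind, even in rank two.

The closed paths which do not cross themselves are the vertices of a graph $\mathcal G$, and we obtain the following counterpart of \eqref{eq:akv}.

\begin{theom}
For every essential $\alpha$,
$$\mult\alpha=\sum_{\ell\mid\alpha}\frac{\mu(\ell)}{\ell}\sum_{\wt\mathbf m=\alpha/\ell}\bigl|\pi^{\mathcal G}_{\mathbf m}(q)[q]\bigr|.$$
\end{theom}

Some replacement for $G$ is unavoidable, since in general the multiplicities depend on the entries of $A$. In rank two everything becomes elementary. We state the symmetric case here.

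\begin{theom}
Let $a_{12}=a_{21}=-a$ with $a\ge3$, and let $\tau=\frac12(a+\sqrt{a^2-4})$. The multiplicity of a positive imaginary root $k_1\alpha_1+k_2\alpha_2$ is the number of primitive necklaces with $k_1$ ones and $k_2$ twos in which each run is shorter than $\tau$ times the preceding run.
\end{theom}

This inequality is due to Tingley \cite{T}, who imposed it on Dyck paths and obtained an upper bound. Imposing it cyclically gives the exact value. The paper \cite{AKV} also constructs bases of the root spaces in its range; we do not extend that result.

The proof is a fixed point argument. The LS paths issuing from a vector define a weighted multivalued self-map of the imaginary cone. After normalization this map is continuous, and its degree is the inverse of the denominator. The closed paths are its attracting periodic orbits. The idea of a Lefschetz formula for weighted maps goes back to Darbo \cite{Da}; we prove the case needed directly. We use Littelmann's character formula \cite{Li} and Dyer's shellability theorem \cite{Dy2}. Resolving an LS path into Bruhat covers by perturbation is an idea of Lenart--Postnikov \cite{LP} and Lenart--Shimozono \cite{LS}, which we adapt to boundary directions. Essential elements of Coxeter groups and their spectra were studied by Krammer \cite{Kr} and McMullen \cite{Mc}, and Section~\ref{s4} gives a self-contained account of the facts we use.

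Section~\ref{s2} contains the reduction and basic facts on the imaginary cone. Closed paths are defined in Section~\ref{s3}. Sections~\ref{s4} and~\ref{s5} prepare the proof, which is given in Section~\ref{s6}. The last section treats colorings and examples.

\section{Borcherds algebras and the imaginary cone}\label{s2}

\subsection{}
Let $A=(a_{ij})_{i,j\in I}$ be a Borcherds--Cartan matrix as in \cite[\S2]{AKV}; in particular $A$ is symmetrizable. The positive part $\mathfrak n^+$ of $\mathfrak g(A)$ has generators $e_i$ and relations $(\operatorname{ad}e_i)^{1-a_{ij}}e_j=0$ for $a_{ii}=2$, $j\ne i$, together with $[e_i,e_j]=0$ for $a_{ij}=0$. Put $Q=\bigoplus\Z\alpha_i$, $Q_+=\sum\Z_{\ge0}\alpha_i$ and $\mult\alpha=\dim\mathfrak n^+_\alpha$. To compute $\mult\eta(\mathbf k)$ we may restrict to the support of $\mathbf k$, so we take $I$ finite.

\begin{lem}\label{reduce}
There is a symmetrizable generalized Cartan matrix $A'$ with the same graph as $A$ and the same value of $\mult\eta(\mathbf k)$.
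\end{lem}

\begin{proof}
Choose positive integers $\epsilon_j$ symmetrizing the real part of $A$, and an integer $N\ge\max_i k_i$ with $N\ge1$. Keep the rows of $A$ indexed by real nodes. For imaginary $i$ put $a'_{ii}=2$ and $a'_{ij}=N\epsilon_ja_{ji}$ if $j$ is real. For imaginary $j\neq i$ put $a'_{ij}=-N$ or $0$ according as $a_{ij}\ne0$ or $a_{ij}=0$. Setting $\epsilon_i=1/N$ for imaginary $i$ symmetrizes $A'$. Each new relation has degree greater than $k_i$ in some $e_i$, so it does not affect the weight $\eta(\mathbf k)$.
\end{proof}

Now let $A$ be a generalized Cartan matrix with Weyl group $W$. Call $\xi$ \emph{antidominant} if $\pr\xi{\alpha_i}\le0$ for all $i$. In that case, applying a reduced word to $\xi$ letter by letter never lowers a coordinate.

As long as $\alpha\in Q_+$ is neither simple nor antidominant, replace it by some $s_i\alpha$ of smaller height. This preserves $\mult\alpha$. We end with a simple root (multiplicity $1$), a vector outside $Q_+$ (multiplicity $0$), or an antidominant $\alpha$. In the last case restrict $A$ to the support of $\alpha$. If the support is disconnected, the multiplicity is $0$. If it is affine, then $\alpha$ is a multiple of $\delta$ and its multiplicity is given in \cite[Corollaries 7.4 and 8.3]{Kac}. Otherwise the support is indefinite and $\alpha$ is essential, because $w\alpha\ge\alpha$ for all $w$.

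\emph{From now on $A$ is an indecomposable symmetrizable generalized Cartan matrix of indefinite type.}

\subsection{}
Let $V=\bigoplus\R\alpha_i$, with its invariant form $(\,,)$. Let $R$ be the set of real roots, and $R_+$ the set of positive ones. The hyperplanes $\gamma^\perp$, $\gamma\in R$, are the \emph{walls}, and a vector on no wall is \emph{regular}. For $J\subset I$ we write $W_J$, $R_J$, $V_J$ for the usual parabolic objects, and $W_\xi$ is the stabilizer of $\xi$. A weight $\alpha$ is \emph{essential} if it lies in no $wV_J$ with $J\ne I$. An element $u\in W$ is \emph{essential} if it lies in no $wW_Jw^{-1}$ with $J\neq I$. We write $x^\alpha=e^{-\alpha}$ and
$$U=\prod_{\alpha\in Q_+\setminus\{0\}}(1-x^\alpha)^{\mult\alpha}.$$

The closed imaginary cone (cf.\ \cite{Kac,DHR}) is taken here to be
$$K=\{\xi\in V:\ w\xi\text{ has nonnegative coordinates for all }w\in W\}.$$
Let $K^\circ$ be its interior, and write $\xi\preceq\eta$ if $\eta-\xi\in K$. By \cite[Theorem 4.3]{Kac} there is a vector $o$ with positive coordinates and $(o,\alpha_i)<0$ for all $i$. These conditions are open, so $o\in K^\circ$. Note that $\hgt(wo)\ge c\,\ell(w)$ for a constant $c>0$.

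\begin{lem}\label{cone}
Let $v\in K^\circ$ and $\xi\in K$.
\begin{enumerate}
\item[(i)] $\pr\xi\beta\le\hgt\xi/\hgt\beta$ for all $\beta\in R_+$.
\item[(ii)] The vector $v$ is conjugate to a unique antidominant vector, and $W_v$ is finite and generated by reflections. The walls are locally finite in $K^\circ$.
\item[(iii)] An antidominant vector with positive coordinates lies in $K^\circ$.
\item[(iv)] $(v,\xi)<0$ if $\xi\ne0$. Hence $-(v,\cdot)$ is comparable to $\hgt$ on $K$.
\item[(v)] The set $\{(v,gv):g\in W\}$ is discrete, and $(v,gv)=(v,v)$ only if $gv=v$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) says that $\hgt s_\beta\xi\ge0$. Since $v\succeq\varepsilon o$ for some $\varepsilon>0$, part (i) shows that $(v,\beta)<0$ for all but finitely many $\beta\in R_+$, locally uniformly in $v$. Thus $-v$ is interior to the Tits cone, and (ii) follows from \cite[Proposition 3.12]{Kac}.

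For (iii), the set $J$ of nodes orthogonal to the given vector is of finite type by \cite[Theorem 4.3]{Kac}. So every nearby vector is $W_J$-conjugate to a positive antidominant one, and lies in $K$.

For (iv), conjugating $v$ to be antidominant gives $(v,\xi)\le0$. Apply this to $v-\varepsilon o$.

In (v), discreteness follows from (iv) and $\hgt(gv)\ge\varepsilon c\,\ell(g)$. Take $v$ antidominant and $g\ne e$ minimal in $gW_v$. The first reflection $s_i$ applied in $g$ has $(v,\alpha_i)<0$, and it raises the $i$-th coordinate. Hence $(v,gv-v)<0$.
\end{proof}

For regular $v\in K^\circ$, the \emph{chamber} of $v$ is the element $w$ such that $w^{-1}v$ is antidominant. For $\beta\in R_+$ we have $s_\beta w>w$ in the Bruhat order exactly when $(v,\beta)<0$. Since $W\to W/W_J$ preserves the Bruhat order, we have:
\begin{equation}\label{convex}
\parbox{0.85\textwidth}{an increasing chain of reflections $w<s_{\beta_1}w<s_{\beta_2}s_{\beta_1}w<\cdots$ which ends in $wW_J$ stays in $wW_J$, and all its roots $\beta_j$ lie in $wR_J$.}
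\end{equation}

Let $\rho(u)\ge1$ be the spectral radius of $u\in W$ on $V$. By the Perron--Frobenius theorem for cones, $\rho(u)$ has an eigenvector in $K$. Moreover $\hgt(u^mo)\ge c\rho(u)^m$ for some $c>0$, and $uv\preceq zv$ with $v\in K^\circ$ implies $\rho(u)\le z$. For $z>\rho(u)$ put
\begin{equation}\label{curve}
v_u(z)=(z-u)^{-1}o=\sum_{m\ge0}z^{-m-1}u^mo\ \in K^\circ .
\end{equation}
As $z\downarrow\rho(u)$, the height of $v_u(z)$ tends to infinity. So every limit direction of $v_u(z)$ is an eigenvector in $K$ for $\rho(u)$.

\section{Closed paths and root multiplicities}\label{s3}

\subsection{}
For $u\in W$ let $N(u)=\{\gamma\in R_+:u\gamma<0\}$, and for $\xi\in V$ put
$$\ell_\xi(u)=-\sum_{\gamma\in N(u)}\sgn(\xi,\gamma)=\frac12\sum_{\gamma\in R}\bigl(1_{u\gamma>0}-1_{\gamma>0}\bigr)\sgn(\xi,\gamma).$$
The second expression shows that $\ell_\xi(u'u)=\ell_\xi(u)+\ell_{u\xi}(u')$. In particular $\ell_\xi$ vanishes on $W_\xi$ when this group is finite. If $\xi\in K^\circ$ is regular with chamber $w$, then $\ell_\xi(u)=\ell(uw)-\ell(w)$.

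\begin{defn}
Let $\xi\in K$ and $t>0$.
\begin{enumerate}
\item[(i)] A \emph{step} is a move $\xi\to s_\beta\xi$, where $\beta\in R_+$, $(\xi,\beta)<0$ and $\ell_\xi(s_\beta)=1$. It is a \emph{$t$-step} if $t\pr\xi\beta\in\Z$.
\item[(ii)] There is a \emph{fold} $\xi\xrightarrow{t}\eta$ if $\eta$ is reached from $\xi$ by a nonempty chain of $t$-steps. The chain is not part of the data. The \emph{weight} of the fold is $t(\eta-\xi)\in Q_+$.
\item[(iii)] A \emph{path} from $\xi$ is a sequence of folds $\xi=\xi_0\xrightarrow{t_1}\xi_1\xrightarrow{t_2}\cdots\xrightarrow{t_r}\xi_r$ with $r\ge0$ and $t_1>\dots>t_r$. Its weight is the sum of the weights of its folds.
\item[(iv)] A \emph{closed path} is a sequence of folds $\xi_{j-1}\xrightarrow{t_j}\xi_j$ in $K$, indexed by $j\in\Z$, with $t_j>t_{j+1}$ and such that
$$\xi_{j+r}=\rho\,\xi_j,\qquad t_{j+r}=t_j/\rho\qquad(j\in\Z)$$
for some $r\ge1$ and $\rho>1$. Its weight is the total weight of $r$ consecutive folds, for the least such $r$. Closed paths are identified under shifts of $j$ and under the rescalings $(\xi_j,t_j)\mapsto(c\xi_j,t_j/c)$, $c>0$.
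\end{enumerate}
\end{defn}

The \emph{height} of a fold or a path is the height of its weight.

\subsection{}
Sections~\ref{s4}--\ref{s6} are devoted to the following theorem.

\begin{thm}\label{main}
If $\alpha\in Q_+$ is essential, then $\mult\alpha$ is the number of closed paths of weight $\alpha$.
\end{thm}

\begin{rem}
The count is a finite procedure. A chain of steps through one period gives a word $(\beta_1,n_1),\dots,(\beta_p,n_p)$ with $\beta_j\in R_+$, $n_j\ge1$ and $\sum n_j\beta_j=\alpha$. Put $u_j=s_{\beta_j}\cdots s_{\beta_1}$. By Section~\ref{s4}, $\xi_0$ must be the limit direction of $v_{u_p}(z)$ as $z\downarrow\rho(u_p)$. One then checks that each reflection is a step, and that the numbers $n_j/|\pr{u_{j-1}\xi_0}{\beta_j}|$ decrease weakly when the word is repeated. Steps with equal values merge into one fold.
\end{rem}

\section{Essential elements}\label{s4}

\subsection{}
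We begin with a uniform estimate.

\begin{lem}\label{thick}
For every $C\ge1$ there are a compact set $\mathcal C\subset K^\circ$ of antidominant vectors and a constant $C'$ with the following property. Suppose that $v\in K^\circ$ and $uv\preceq Cv$, that $w^{-1}v$ is antidominant, and that $w^{-1}uw$ lies in no $W_J$ with $J\ne I$. Then $w^{-1}v\in\R_{>0}\,\mathcal C$, and
$$\eta\preceq C'\,\frac{(\eta,v)}{(v,v)}\,v\qquad\text{for all }\eta\in K.$$
\end{lem}

\begin{proof}
We may take $w=e$ and $\hgt v=1$. Write $v=\sum c_i\alpha_i$ and apply a reduced word for $u$ to $v$. Every $s_i$ occurs in this word. At its first occurrence the $i$-th coordinate becomes at least $c_j-c_i$, for any neighbor $j$ of $i$, and it never drops afterwards. Hence $c_j\le(C+1)c_i$. As the graph is connected, all $c_i$ are bounded below by a positive constant depending only on $C$. The antidominant vectors of height $1$ obeying this bound form a compact set, which lies in $K^\circ$ by Lemma~\ref{cone}(iii). The inequality follows from compactness and Lemma~\ref{cone}(iv).
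\end{proof}

\begin{lem}\label{interior}
Let $u$ be essential and suppose $uv\preceq\rho v$ for some $v\in K^\circ$. If $\eta\in K$, $u\eta\preceq\rho\eta$ and $(\eta,\eta)<0$, then $\eta\in K^\circ$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{thick} to $\eta+sv$ and let $s\downarrow0$. This gives $o\preceq C''\eta$ for some $C''$.
\end{proof}

\subsection{}
The next proposition recognizes essential elements from the curve \eqref{curve}.

\begin{prop}\label{ess}
For $u\in W$ the following are equivalent.
\begin{enumerate}
\item[(a)] $u$ is essential.
\item[(b)] There are $z_k\downarrow\rho(u)$ and $w_k\in W$ such that $w_k^{-1}v_u(z_k)$ is antidominant and $w_k^{-1}uw_k$ lies in no $W_J$ with $J\ne I$.
\item[(c)] There are $\xi,\xi^-\in K$ and $\rho>1$ with $u\xi=\rho\xi$, $u\xi^-=\rho^{-1}\xi^-$ and $\xi+\xi^-\in K^\circ$.
\end{enumerate}
\end{prop}

\begin{proof}
Clearly (a) implies (b). For (c)$\Rightarrow$(a) we prove slightly more:
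\begin{equation}\label{crit}
\text{if $\xi+\zeta\in K^\circ$, $u\xi=\rho\xi$ with $\rho>1$, and $u^m\zeta\to0$, then $u$ is essential.}
\end{equation}
Indeed, suppose $u\in wW_Jw^{-1}$ and $i\notin J$. The $i$-th coordinate of $w^{-1}(\cdot)$ is a $u$-invariant linear form. It is positive on $K^\circ$, but it vanishes on $\xi$ and on $\zeta$, a contradiction.

Assume (b), and put $\rho=\rho(u)$, $v_k=v_u(z_k)$ and $y_k=w_k^{-1}uw_k$. Since $uv_k\preceq z_kv_k$, Lemma~\ref{thick} gives $w_k^{-1}v_k=c_k\bar v_k$ with $\bar v_k\in\mathcal C$. From $y_k\bar v_k\preceq z_k\bar v_k$ we see that $\hgt(y_ko)$ is bounded. After passing to a subsequence, $y_k=y$ is constant and $\bar v_k\to v\in\mathcal C$. It suffices to prove (c) for $y$. We have
$$\zeta_0:=\rho v-yv=\lim_k c_k^{-1}w_k^{-1}o\ \in K.$$
The group $W_v$ is a proper standard parabolic subgroup, so $yv\ne v$. Hence $\hgt yv>\hgt v$, and $\rho>1$.

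Invariance of the form gives $(z_k^2-1)(v_k,v_k)=2z_k(v_k,o)-(o,o)$. The right side tends to $-\infty$, so $c_k\to\infty$. Therefore $(\zeta_0,y^m\zeta_0)=\lim c_k^{-2}(o,u^mo)=0$ for all $m\in\Z$.

The sequence $\rho^{-m}y^mv$ decreases for $\preceq$. It converges to some $\xi\in K$ with $y\xi=\rho\xi$, and
$$\zeta:=v-\xi=\sum_{m\ge0}\rho^{-m-1}y^m\zeta_0\ \in K.$$
It follows that $(y^m\zeta,\zeta)=0$ and $(y^m\zeta,v)=\rho^{-m}(\zeta,\xi)$. By Lemma~\ref{cone}(iv), $y^m\zeta\to0$. So $y$ is essential by \eqref{crit}.

Choose an eigenvector $\xi^-\in K$ of $y^{-1}$ for the eigenvalue $\rho(y^{-1})\ge1$. Then $(\xi^-,\zeta)=(y^m\xi^-,y^m\zeta)\to0$, so $(\xi^-,\xi)=(\xi^-,v)<0$. Invariance of the form now forces $y\xi^-=\rho^{-1}\xi^-$. Finally $\xi+\xi^-\in K^\circ$ by Lemma~\ref{interior}.
\end{proof}

\subsection{}
A vector $\xi$ as in Proposition~\ref{ess}(c) will be called \emph{axial}, and more precisely an axial vector of $u$. The set of axial vectors is stable under $W$ and under positive scaling.

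\begin{prop}\label{axial}
Let $u,\xi,\xi^-,\rho$ be as in Proposition~\ref{ess}\,(c).
\begin{enumerate}
\item[(i)] We have $\rho=\rho(u)$, and every eigenvector of $u$ in $K$ with eigenvalue greater than $1$ is a multiple of $\xi$. In particular the direction of $v_u(z)$ tends to $\xi$ as $z\downarrow\rho$.
\item[(ii)] $W_\xi$ is finite, is generated by reflections, and fixes $\xi^-$.
\item[(iii)] If $u'\xi=\rho'\xi$ with $u'\in W$ and $\rho'>1$, then $u'$ is essential with axial vector $\xi$.
\item[(iv)] All coordinates of $\xi$ are positive.
\end{enumerate}
\end{prop}

\begin{proof}
Put $v=\xi+\xi^-$. The vectors $\xi$ and $\xi^-$ are isotropic, so $(\xi,\xi^-)<0$.

(i) Since $uv\preceq\rho v$, we have $\rho=\rho(u)$. Let $\eta\in K\setminus\{0\}$ have an eigenvalue greater than $1$. Then $(\eta,\xi)=0$, so $(\eta,\xi^-)<0$ and the eigenvalue is $\rho$. By Lemma~\ref{interior}, $\eta+\xi^-\in K^\circ$, so $\xi\preceq C(\eta+\xi^-)$ for some $C$. Applying $\rho^{-m}u^m$ and letting $m\to\infty$ gives $\xi\preceq C\eta$. Now take $s$ maximal with $\eta-s\xi\in K$. If $\eta-s\xi\ne0$, the same argument applied to this vector contradicts maximality.

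(ii) For $g\in W_\xi$ and $m\geq0$ we compute
$$(v,u^{-m}gu^mv)=(v,v)+\rho^{-2m}(\xi^-,g\xi^-).$$
Discreteness in Lemma~\ref{cone}(v) gives $(\xi^-,g\xi^-)=0$, and the case $m=0$ then gives $gv=v$. So $W_\xi$ fixes $\xi^-$ and is the stabilizer of a vector in the finite reflection group $W_v$. Such a stabilizer is generated by reflections.

(iii) The essential element $u''=u'uu'^{-1}$ sends $\xi$ to $\rho\xi$, so it lies in $uW_\xi$. By (ii), both $\xi^-$ and $u'\xi^-$ are eigenvectors of $u''^{-1}$ for $\rho$. They are proportional by (i), and $(\xi,\xi^-)\neq0$ gives $u'\xi^-=\rho'^{-1}\xi^-$.

(iv) If some coordinate of $\xi$ vanished, that coordinate of $u^mv$ would tend to $0$. But all $W$-conjugates of $v$ are coordinatewise at least its antidominant conjugate, whose coordinates are positive.
\end{proof}

\begin{lem}\label{weight}
A closed path has essential weight if and only if its vectors $\xi_j$ are axial.
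\end{lem}

\begin{proof}
Summation by parts shows that the weight is $\sum_{j=1}^r(t_j-t_{j+1})\xi_j$. If the $\xi_j$ are axial, every conjugate of this vector has positive coordinates by Proposition~\ref{axial}(iv). So it is essential.

Conversely, let $u$ be the product of the reflections in a chain of steps through one period, so that $u\xi_0=\rho\xi_0$. If $u$ is essential, then $\xi_0$ is axial by Proposition~\ref{axial}(i). Suppose instead that $u\in wW_Jw^{-1}$ with $J\ne I$. Then $w^{-1}\xi_0\in V_J\cap K$. For $\gamma\in R_+\setminus R_J$ we have $(w^{-1}\xi_0,\gamma)\le0$, since otherwise $s_\gamma w^{-1}\xi_0$ would have a negative coordinate. Choose $\varepsilon>0$ small such that $\xi_0+\varepsilon wo$ is regular. Its chamber lies in $wW_J$, and the reflections of the chain carry it along an increasing Bruhat chain ending in $uwW_J=wW_J$. By \eqref{convex} the weight lies in $wV_J$.
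\end{proof}

\section{Paths near a wall}\label{s5}

\subsection{}
Fix $d\ge1$. In this section and the next we work over the ring $\Lambda$ of rational power series in the $x^{\alpha_i}$ modulo terms of degree greater than $d$. For $\xi\in K$ define the formal sum
$$P(\xi)=\sum_{\text{paths from }\xi}x^{\wt}\,[\xi_r].$$
The \emph{degree} of such a formal sum is the sum of its coefficients.

Call $\xi\in K$ \emph{tame} if $W_\xi$ is finite and generated by reflections. Interior vectors and axial vectors are tame. Call $\xi'\in K^\circ$ \emph{generic} if the numbers $\pr{\xi'}\gamma$, $\gamma\in R_+$, are nonzero and have pairwise irrational ratios. This excludes only countably many hyperplanes. Indeed, distinct $\gamma,\gamma'\in R_+$ are not proportional modulo the radical of the form: otherwise $s_{\gamma'}s_\gamma$ would move $o$ by a nonzero vector of the radical, contrary to Lemma~\ref{cone}(v).

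A fold starting at a generic vector is a single step. So a path from a generic $\xi'$ is a word $(\beta_1,n_1),\dots,(\beta_r,n_r)$ of weight $\sum n_j\beta_j$ with the following properties. With $u_j=s_{\beta_j}\cdots s_{\beta_1}$, each $u_{j-1}\xi'\to u_j\xi'$ is a step, and the times $t_j=-n_j/\pr{u_{j-1}\xi'}{\beta_j}$ decrease strictly. There are finitely many words of height at most $d$. Hence
$$P(\xi')=\sum_up_u(\xi')[u\xi'],$$
where finitely many $p_u$ are nonzero, and each is constant on the regions of a finite hyperplane arrangement.

\begin{prop}\label{special}
Let $\xi$ be tame. For all generic $\xi'$ close enough to $\xi$,
$$\sum_up_u(\xi')[u\xi]=c(\xi')\,P(\xi),$$
where $c(\xi')$ is the generating function of the paths from $\xi'$ all of whose roots are orthogonal to $\xi$.
\end{prop}

\begin{proof}
For a path from $\xi'$ put $\bar t_j=n_j/|\pr{u_{j-1}\xi}{\beta_j}|\in(0,\infty]$. Only finitely many words are involved. So if $\xi'$ is close enough to $\xi$, then $\pr{u_{j-1}\xi}{\beta_j}\le0$ and the $\bar t_j$ decrease weakly. Moreover $\bar t_j>\bar t_{j+1}$ implies $t_j>t_{j+1}$.

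Thus the paths from $\xi'$ are exactly the concatenations of paths with constant $\bar t$, taken in decreasing order of $\bar t$. The initial block with $\bar t=\infty$ does not move $\xi$, and it contributes $c(\xi')$. For the other blocks we apply the following lemma to the finitely many pairs $(\eta,t)$ that occur.
\end{proof}

\begin{lem}
Let $\eta$ be tame and $0<t<\infty$, and let $\eta'$ be generic and close enough to $\eta$. Consider the nonempty paths from $\eta'$ of height at most $d$ whose numbers $\bar t_j$, computed from $\eta$, all equal $t$. Sending such a path to $u_r\eta$ is a weight-preserving bijection onto the set of folds $\eta\xrightarrow{t}\eta^*$ of height at most $d$.
\end{lem}

\begin{proof}
Let $W'$ be generated by $W_\eta$ and the reflections $s_\beta$ with $\beta\in R_+$, $\hgt\beta\le d$ and $t\pr\eta\beta\in\Z$. Let $R'$ be the set of roots whose reflections lie in $W'$. By \cite{Dy1}, $W'$ is a Coxeter group of finite rank with positive roots $R'_+=R'\cap R_+$, and its length function is $\ell'(w)=|N(w)\cap R'|$.

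We have $t(w\eta-\eta)\in Q$ for $w\in W'$. Consequently $t\pr{w\eta}\gamma\in\Z$ for all $\gamma\in R'$, and all the paths and folds in question use only roots in $R'$.

By Lemma~\ref{cone}(i), only finitely many $\gamma\in R'_+$ satisfy $(\eta,\gamma)>0$. Hence $\eta=y\lambda$ with $y\in W'$ and $(\lambda,\gamma)\le0$ for all $\gamma\in R'_+$. The stabilizer of $\lambda$ is a finite standard parabolic subgroup $W'_J$ of $W'$. As $\eta'$ is close to $\eta$, we can choose $y$ in its coset so that $\lambda'=y^{-1}\eta'$ pairs negatively with all of $R'_+$.

We only need the elements $w\in W'$ with $t\hgt(w\lambda-\eta)\le d$. They form a finite union of cosets $wW'_J$, closed downwards in the Bruhat order of $W'$. For such $w$ put
$$D(w)=-\sum_{\gamma\in N(w)\setminus R'}\sgn(\lambda,\gamma).$$
No root outside $R'$ is orthogonal to $\lambda$. So for $\eta'$ close enough to $\eta$,
$$\ell_{\lambda'}(w)=\ell'(w)+D(w),\qquad \ell_\lambda(w)=\ell'(wW'_J)+D(w),$$
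where $\ell'(wW'_J)$ is the least length in the coset. The second formula shows that $D$ is constant on cosets. The first shows that $D$ is weakly increasing. Indeed, a cover $w\lessdot s_\beta w$ in $W'$ has $(w\lambda',\beta)<0$, whence $\ell_{w\lambda'}(s_\beta)\ge1$.

It follows that the steps with roots in $R'$ are, on $W'\lambda'$, the covers of $W'$ along which $D$ is constant. On $W'\lambda$ they are the covers of $W'/W'_J$ along which $D$ is constant. This gives two descriptions.
\begin{enumerate}
\item[(1)] There is a fold $\eta\xrightarrow{t}w\lambda$ if and only if $wW'_J>yW'_J$ and $D(w)=D(y)$.
\item[(2)] The paths in the lemma are the saturated chains $y=w_0\lessdot\dots\lessdot w_r$ in $W'$ with $r\ge1$ and $D(w_r)=D(y)$ whose labels $\gamma_j\in R'_+$, defined by $w_j=w_{j-1}s_{\gamma_j}$, satisfy
$$\theta(\gamma_1)>\dots>\theta(\gamma_r)>0,\qquad\text{where }\theta(\gamma)=(\lambda,\gamma)/(\lambda',\gamma).$$
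\end{enumerate}
In (2) we have used that $n_j=-t\pr\lambda{\gamma_j}$ and $t_j=t\,\theta(\gamma_j)$.

The function $\theta\ge0$ vanishes exactly on the positive roots of $W'_J$. It is injective on the other positive roots, because $\lambda'$ is generic. Order $R'_+$ by decreasing $\theta$, breaking ties lexicographically by further ratios $\phi(\gamma)/(\lambda',\gamma)$ with $\phi$ linear. This is a reflection order in which the roots of $W'_J$ come last. Dyer's theorem \cite[Proposition 4.3]{Dy2} states that, for a reflection order, every Bruhat interval has exactly one maximal chain with increasing labels.

Take a coset $wW'_J>yW'_J$, and let $w^*$ be its longest element, so that $w^*>y$. The increasing chain from $y$ to $w^*$ first uses labels with $\theta>0$, and then labels from $W'_J$. Its first part therefore ends in $wW'_J$. Conversely, any increasing chain from $y$ with $\theta>0$ which ends in $wW'_J$ can be continued inside this coset to an increasing chain ending at $w^*$. So there is exactly one such chain, and (1) and (2) give the bijection. Both weights equal $t(w\lambda-\eta)$.
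\end{proof}

\subsection{}
For generic $\xi'$ put $G(\xi')=\prod(1-x^\gamma)^{-1}$, the product being over all $\gamma\in R_+$ with $(\xi',\gamma)>0$.

\begin{prop}\label{degree}
For every generic $\xi'$ we have $G(\xi')\deg P(\xi')=U^{-1}$.
\end{prop}

\begin{proof}
Near a regular $\xi\in K^\circ$, Proposition~\ref{special} gives $\deg P(\xi')=\deg P(\xi)$. Suppose next that $\xi\in K^\circ$ lies on exactly one wall $\gamma^\perp$, with $\gamma\in R_+$. Then $c(\xi')=(1-x^\gamma)^{-1}$ if $(\xi',\gamma)<0$, and $c(\xi')=1$ otherwise. This exactly compensates the jump of $G$. So $G\deg P$ is constant, and its value is $\deg P(o')$ for any strictly antidominant $o'\in Q\cap K^\circ$.

Let $\lambda=-No'$ with $N>d$. Littelmann's formula \cite{Li} states that $\operatorname{ch}L(\lambda)=\sum e^{\pi(1)}$, summed over the LS paths $\pi=(\tau_1>\dots>\tau_s;\ 0<a_1<\dots<a_s=1)$ of shape $\lambda$. Here $\tau_{j+1}$ is joined to $\tau_j$ by a chain of Bruhat covers $\kappa\lessdot s_\beta\kappa$ with $a_j\pr{\kappa\lambda}\beta\in\Z$. If $\hgt(\lambda-\pi(1))\le d$, then $\tau_s=e$, since $N>d$. Reading $\pi$ backwards and putting $t=Na$ gives a path from $o'$ of weight $\lambda-\pi(1)$. Every path from $o'$ of height at most $d$ arises in this way, because its times are at most $d<N$. Finally $e^{-\lambda}\operatorname{ch}L(\lambda)=U^{-1}$ in $\Lambda$ by the Weyl--Kac formula.
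\end{proof}

\section{A fixed point formula and the proof of the main theorem}\label{s6}

\subsection{}
A \emph{weighted map} is a finitely supported family $a=(a_u)_{u\in W}$ of $\Lambda$-valued functions on the generic vectors, subject to two conditions. First, each $a_u$ is constant on the regions of a finite arrangement of linear hyperplanes. Second, for every tame $\xi$ the formal sum
$$a(\xi)=\sum_ua_u(\xi')[u\xi]$$
is the same for all generic $\xi'$ close enough to $\xi$.

We regard $a$ as an operator on the free $\Lambda$-module spanned by the tame vectors, and write $a(\xi\to\eta)$ for the coefficient of $[\eta]$ in $a(\xi)$. Weighted maps form an algebra under composition. The degree $\deg a=\sum_ua_u$ is locally constant on $K^\circ$, hence constant, and $\deg$ is an algebra homomorphism.

The second condition, applied at regular vectors, shows that the arrangement may be taken to consist of walls. Applied at vectors lying on a single wall, it gives:
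\begin{equation}\label{jump}
\text{$a_u+a_{us_\gamma}$ takes the same value on any two regions of $K^\circ$ adjacent along $\gamma^\perp$.}
\end{equation}

From now on we choose $o$ generic, and such that no curve $v_u(z)$ meets the intersection of two distinct walls. For given $u$ and a given pair of walls, the excluded $o$ form a one-parameter family of subspaces of codimension two. So only a set of measure zero is excluded. Each $v_u(z)$ is then generic for all but countably many $z$.

\begin{lem}\label{lef}
Let $(f_u)_{u\in W}$ be a finitely supported family of functions on the regions cut out in $K^\circ$ by finitely many walls. If it satisfies \eqref{jump}, then
$$\sum_uf_u(o)=\sum_u\ \lim_{z\downarrow\rho(u)}f_u(v_u(z)).$$
\end{lem}

\begin{proof}
The curves $v_u$ are rational in $z$, so they cross the given walls finitely often and the limits exist. For large $z$ the sum $\sum_uf_u(v_u(z))$ equals the left side, because $zv_u(z)\to o$. Let $z$ decrease, and freeze the term indexed by $u$ when $z$ reaches $\rho(u)$. We must show that the sum never changes.

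Suppose that $v=v_u(z_0)$ lies on $\gamma^\perp$, where $z_0>\rho(u)$. Put $u'=us_\gamma$. Then $u'v=z_0v-o\preceq(z_0-\varepsilon)v$ for some $\varepsilon>0$. Hence $\rho(u')<z_0$ and $v_{u'}(z_0)=v$. So the terms which meet a wall at $z_0$ come in pairs $\{u,u'\}$. Since $u'-u=-\pr{\cdot}\gamma\,u\gamma$ has rank one,
$$\pr{v_u(z)}\gamma=\bigl(1+\pr{(z-u)^{-1}u\gamma}\gamma\bigr)\pr{v_{u'}(z)}\gamma=\frac{\det(z-u')}{\det(z-u)}\,\pr{v_{u'}(z)}\gamma .$$
Both determinants are positive near $z_0$. Thus $v_u(z)$ and $v_{u'}(z)$ lie on the same side of $\gamma^\perp$, and by \eqref{jump} the sum of the two terms does not change.
\end{proof}

\subsection{}
Put $\Phi_u=G\,p_u$. If $\xi$ is tame and $\xi'$ is generic and close to $\xi$, then $\sum_u\Phi_u(\xi')[u\xi]$ is a scalar multiple of $P(\xi)$ by Proposition~\ref{special}. Its degree is $U^{-1}$ by Proposition~\ref{degree}. Hence $\Phi$ is a weighted map, and
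\begin{equation}\label{phi}
\Phi(\xi)=g(\xi)P(\xi),\qquad g(\xi)=\bigl(U\deg P(\xi)\bigr)^{-1}.
\end{equation}
As $\Phi-1$ is nilpotent, $a=\log\Phi$ is a weighted map of degree $-\log U$. Lemma~\ref{lef} gives
\begin{equation}\label{sum}
-\log U=\sum_uc_u,\qquad c_u=\lim_{z\downarrow\rho(u)}a_u(v_u(z)).
\end{equation}
We treat inessential and essential $u$ separately.

\begin{lem}\label{iness}
If $u$ is not essential, then $c_u$ involves no essential weight.
\end{lem}

\begin{proof}
The operator $\Phi$ is triangular for the Bruhat order on the orbit of a generic vector. In particular $c_e=\log G(o)=0$.

Let $u\ne e$. Choose $z$ close to $\rho(u)$ with $\xi'=v_u(z)$ generic, and let $w$ be the chamber of $\xi'$. By Proposition~\ref{ess}, $uw\in wW_J$ for some $J\ne I$. By \eqref{convex}, $c_u=a_u(\xi')$ is an off-diagonal entry of the logarithm of the block of $\Phi$ indexed by $wW_J$, and the paths in this block use only roots in $wR_J$. The factors of $G$ coming from roots outside $wR_J$ are the same on all chambers of $wW_J$. They form a scalar factor of the block, which affects only the diagonal of its logarithm. So $c_u$ involves only weights in $wV_J$.
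\end{proof}

Consider operators $b$ on the span of the axial vectors which commute with positive scaling, and for which $b(\xi)$ is supported on $F\xi$ for a finite set $F\subset W$ independent of $\xi$. Put
$$\Tr b=\sum_{\xi}\ \sum_{\rho>1}b(\xi\to\rho\xi),$$
where $\xi$ runs over the axial vectors up to scaling. The sum is finite by Proposition~\ref{axial}(i) and (iii). We have $\Tr bb'=\Tr b'b$, since both sides are sums over the cycles $\xi\to\eta\to\rho\xi$.

\begin{lem}\label{trace}
The sum of the $c_u$ over all essential $u$ is $\Tr\log P$.
\end{lem}

\begin{proof}
By Proposition~\ref{axial}, the essential elements are partitioned into the cosets $X=\{u:u\xi=\rho\xi\}$ of $W_\xi$, where $\xi$ is axial up to scaling and $\rho>1$. Fix such a coset.

Near $\xi$, each $a_u$ depends only on the region for the walls through $\xi$. For $u\in X$ let $f_u$ be the function on the regions of this finite arrangement which agrees with $a_u$ near $\xi$, and put $f_u=0$ for $u\notin X$. The open cone $K^\circ$ contains a $W_\xi$-fixed vector. So every face of the arrangement meets $K^\circ$ arbitrarily close to $\xi$. Since $X$ is stable under right multiplication by $W_\xi$, the family $(f_u)$ inherits \eqref{jump} from $a$.

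For $u\in X$ the direction of $v_u(z)$ tends to $\xi$, so $c_u=\lim f_u(v_u(z))$. Lemma~\ref{lef} now gives
$$\sum_{u\in X}c_u=\sum_{u\in X}f_u(o)=a(\xi\to\rho\xi).$$
Summing over $X$ we obtain $\Tr\log\Phi$. By \eqref{phi}, $\Phi$ is the product of $P$ and the diagonal operator $g$. The Campbell--Hausdorff formula gives $\Tr\log\Phi=\Tr\log g+\Tr\log P$, and $\Tr\log g=0$ because $\log g$ is diagonal.
\end{proof}

\subsection{}
It remains to identify the trace.

\begin{lem}\label{cycles}
We have $\Tr\log P=\sum_\pi\sum_{\ell\ge1}x^{\ell\wt\pi}/\ell$, where $\pi$ runs over the closed paths with axial vectors.
\end{lem}

\begin{proof}
Consider sequences $\sigma$ of folds $\xi_0\xrightarrow{t_1}\cdots\xrightarrow{t_r}\xi_r=\rho\xi_0$ between axial vectors, up to scaling, with $r\geq1$ and no condition on the times. Extend the times by $t_{j+r}=t_j/\rho$, and let $E(\sigma)=\{j\in\Z/r:t_j\le t_{j+1}\}$. Since $\rho>1$, we have $E(\sigma)\ne\Z/r$.

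The terms of $\Tr(P-1)^m$ correspond to pairs $(\sigma,B)$, where $B\subset\Z/r$ is the set of points at which $\sigma$ is cut into paths. The conditions on $B$ are $|B|=m$, $0\in B$ and $B\supset E(\sigma)$. The group $\Z/r$ acts on pairs by rotation, so we may drop the condition $0\in B$ at the cost of a factor $m/r$. Therefore
$$\Tr\log P=\sum_\sigma\frac{x^{\wt\sigma}}{r}\sum_{B\supset E(\sigma),\ B\ne\emptyset}(-1)^{|B|-1}.$$
The inner sum is $1$ if $E(\sigma)=\emptyset$, and $0$ otherwise. A closed path of least period $r_0$ accounts for exactly $r_0$ sequences $\sigma$ of each length $\ell r_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C(\alpha)$ be the number of closed paths of weight $\alpha$, and take $d\ge\hgt\alpha$. For essential $\alpha$, equation \eqref{sum} and Lemmas~\ref{weight} and \ref{iness}--\ref{cycles} give
$$\sum_{\ell\mid\alpha}\frac1\ell\mult(\alpha/\ell)=\sum_{\ell\mid\alpha}\frac1\ell\,C(\alpha/\ell).$$
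Every $\alpha/\ell$ is essential, so the theorem follows by induction on the height.
\end{proof}

\section{Chromatic polynomials and necklaces}\label{s7}

\subsection{}
Call a closed path \emph{simple} if the folds in its least period are distinct up to rescaling. Let $\mathcal G$ be the graph whose vertices are the simple closed paths of essential weight, two of them being adjacent if they share a fold. For a finitely supported tuple $\mathbf m=(m_\pi)$ of nonnegative integers put $\wt\mathbf m=\sum m_\pi\wt\pi$ and $|\mathbf m|=\sum m_\pi$. As in \cite{AKV}, $\pi^{\mathcal G}_{\mathbf m}(q)$ counts the ways to give each vertex $\pi$ a set of $m_\pi$ out of $q$ colors, so that adjacent vertices receive disjoint sets.

\begin{cor}
We have
$$\prod_{\alpha\ \mathrm{essential}}(1-x^\alpha)^{q\mult\alpha}=\sum_{\mathbf m}(-1)^{|\mathbf m|}\,\pi^{\mathcal G}_{\mathbf m}(q)\,x^{\wt\mathbf m}.$$
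Consequently, for every essential $\alpha$,
$$\mult\alpha=\sum_{\ell\mid\alpha}\frac{\mu(\ell)}{\ell}\sum_{\wt\mathbf m=\alpha/\ell}\bigl|\pi^{\mathcal G}_{\mathbf m}(q)[q]\bigr|.$$
\end{cor}

\begin{proof}
Form the directed graph whose vertices are the folds between axial vectors, up to rescaling. Draw an arrow from $\xi\xrightarrow{t}\xi'$ to $\xi'\xrightarrow{t'}\xi''$ whenever $t>t'$. By Lemma~\ref{weight}, its primitive closed walks are the closed paths of essential weight. Modulo any given degree only finitely many of these matter.

Let $T$ be the adjacency matrix, with each fold weighted by $x^{\wt}$. The two classical expansions of $\det(1-T)$, over primitive closed walks and over sets of disjoint cycles \cite{CF}, give
$$\prod_\pi(1-x^{\wt\pi})=\sum_{S\text{ independent in }\mathcal G}(-1)^{|S|}x^{\wt S}.$$
Apply Theorem~\ref{main} and take $q$-th powers. A $q$-tuple of independent sets is a multicoloring, which proves the first formula.

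For the second we argue as in \cite{AKV}: compare coefficients of $q$ and use M\"obius inversion. The coefficient of $q$ in $(-1)^{|\mathbf m|-1}\pi^{\mathcal G}_{\mathbf m}(q)$ is nonnegative, since $\pi^{\mathcal G}_{\mathbf m}$ is a positive multiple of the chromatic polynomial of a graph on $|\mathbf m|$ vertices.
\end{proof}

\subsection{}
Let $I=\{1,2\}$, $a_{12}=-a$ and $a_{21}=-b$, with $ab>4$. Let $\tau_-<\tau_+$ be the roots of $a\tau^2-ab\tau+b$. They are irrational, and the isotropic lines are $k_2=\tau_\pm k_1$.

\begin{cor}
Let $k_1,k_2$ be positive integers with $\tau_-<k_2/k_1<\tau_+$. Then $\mult(k_1\alpha_1+k_2\alpha_2)$ is the number of primitive necklaces with $k_1$ ones and $k_2$ twos such that
\begin{enumerate}
\item[(i)] $n<\tau_+m$ whenever a maximal run $1^m$ is followed by a maximal run $2^n$, and
\item[(ii)] $n>\tau_-m$ whenever a maximal run $2^n$ is followed by a maximal run $1^m$.
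\end{enumerate}
\end{cor}

\begin{proof}
The weight has negative norm, so it is essential. The vectors of a closed path are isotropic, and each $s_i$ interchanges the two isotropic rays. The set $R_+$ consists of the two families $\{\alpha_1,s_1\alpha_2,\dots\}$ and $\{\alpha_2,s_2\alpha_1,\dots\}$. An isotropic vector pairs positively with one family and negatively with the other, and $N(s_\beta)$ lies in the family of $\beta$. So the only steps are simple reflections, and they alternate.

Let $h_j=|\pr\xi{\alpha_i}|$ be the size of the $j$-th step. Starting from $\alpha_1+\tau_+\alpha_2$, the step $s_1$ has size $(\tau_+-\tau_-)/\tau_-$, and the following step $s_2$ has size $\tau_+(\tau_+-\tau_-)/\tau_-$. So $h_{j+1}/h_j=\tau_+$ when $s_2$ follows $s_1$. In the same way $h_{j+1}/h_j=1/\tau_-$ when $s_1$ follows $s_2$. These ratios are irrational, so each fold is a single step, of weight $n_j\alpha_i$ with $n_j=t_jh_j\ge1$. Record it as a run $i^{n_j}$. The inequalities $t_j>t_{j+1}$ become (i) and (ii).
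\end{proof}

\subsection{}
We end with three illustrations.

\begin{example}\mbox{}
\begin{enumerate}
\item Let $a=b=3$. There are eight primitive necklaces with four ones and four twos. Only $1^32^312$ and $1^3212^3$ violate the conditions, so $\mult(4\alpha_1+4\alpha_2)=6$.

\item Let $a_{12}=a_{21}=-2$, $a_{23}=a_{32}=-1$ and $a_{13}=a_{31}=0$. The root $2\alpha_1+2\alpha_2+\alpha_3$ has multiplicity $2$ by \cite{FF}. Its first closed path applies $s_1,s_3,s_2$ with $n=(2,1,2)$; the step sizes are $(2,1,\frac{5+\sqrt5}2)$ and $\rho=\frac{3+\sqrt5}2$. The second applies $s_1,s_3,s_2,s_1,s_2$ with all $n_j=1$; the step sizes are approximately $(1,1,2.21,3.41,4.62)$ and $\rho=3+2\sqrt2$. In both paths the first two steps form a single fold.

\item Closed paths can run inside a wall. Let $a_{31}=a_{32}=-2$, and let the other off-diagonal entries of a $3\times3$ matrix be $-1$. The steps $s_1,s_3,s_1,s_2,s_3,s_2$ with $n=(1,2,1,1,2,1)$ form a closed path with two folds, of weight $2\alpha_1+2\alpha_2+4\alpha_3$. All its vectors $\xi_j$ are orthogonal to $\alpha_3$. This is why Section~\ref{s5} must allow vectors that are not regular.
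\end{enumerate}
\end{example}

\end{document}
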